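\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
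\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\begin{document}
\title[Measure rigidity on the space of 2-lattices]
{A short proof of measure rigidity on the space of 2-lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sargent and Shapira classified the stationary measures of Zariski dense random
walks of $\SL_3(\bR)$ and $\SO(2,1)$ on the space of homothety classes of
rank-2 discrete subgroups of $\bR^3$. We give a short proof of their theorem.
It compares two trajectories that start at the same point and differ only in
their first steps. An entropy count replaces the local limit theorem, and the
absence of atoms in the limit measures no longer needs a separate proof. The
argument works in $\bR^d$ for every $d\ge2$. For $d=2$ it proves the theorem of
Benoist and Quint for $\SL_2(\bR)/\SL_2(\bZ)$.
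\end{abstract}
\maketitle

\section{Introduction}

\subsection{A motivating question}
A \emph{2-lattice} in $\bR^d$ is a discrete subgroup of rank two, and its
\emph{shape} is its class up to similarity. Which shapes occur along the orbit
of a 2-lattice under a group of matrices? Prompted by a conjecture on the
lattices orthogonal to the integer points of a hyperboloid, Sargent and Shapira
\cite{SS} proved that for a compactly generated Zariski dense subgroup of
$\SL_3(\bR)$ the shapes along every orbit are dense. They deduced this from a
classification of stationary measures, which is the main theorem of their
paper. Our purpose is to prove that classification by a much shorter route.

\subsection{Statements of results}
For $d\ge2$ let $X_d$ be the space of homothety classes $[\Lambda]$ of
2-lattices in $\bR^d$. The group $G_d$ of real $d\times d$ matrices of
determinant $\pm1$ acts on it, and the map $\pi:X_d\to\Gr_2(\bR^d)$ that records
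the span of a lattice is equivariant. Each fibre $\pi^{-1}(p)$ is a copy of
$X_2=\SL_2(\bR)/\SL_2(\bZ)$. We write $m_p$ for its $\SL(p)$-invariant
probability measure.

Throughout, $\mu$ is a compactly supported probability measure on $G_d$, its
support generates the group $\Gamma$, and $g_1,g_2,\dots$ are independent with
law $\mu$. A probability measure $\nu$ is \emph{stationary} if $\mu*\nu=\nu$,
and \emph{ergodic} if it is extreme among stationary measures. We call $\mu$
\emph{Zariski dense} if the Zariski closure of $\Gamma$ contains $\SL_d(\bR)$.
Sargent and Shapira take $d=3$ and treat two cases. In \emph{Case I} the Zariski
closure of $\Gamma$ is $\SL_3(\bR)$. In \emph{Case II} it is $\SO(Q)(\bR)$,
where $Q(v)=2v_1v_3-v_2^2$.

In all these situations $\Gr_2(\bR^d)$ has a unique stationary measure
$\bar\nu$, the \emph{Furstenberg measure}. Its \emph{natural lift}
$\int m_p\dd\bar\nu(p)$ is stationary, because $gm_p=m_{gp}$. A measure
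$\int\nu_p\dd\bar\nu(p)$ is a \emph{measure preserving finite extension} of
$\bar\nu$ if, for some fixed $k$, each $\nu_p$ is uniform on $k$ points of
$\pi^{-1}(p)$, and $g\nu_p=\nu_{gp}$ almost surely. For $x\in X_d$ consider the
two sequences
\begin{equation}\label{eq:averages}
\frac1n\sum_{k=1}^n\mu^{*k}*\delta_x
\qquad\text{and}\qquad
\frac1n\sum_{k=1}^n\delta_{g_k\cdots g_1x}.
\end{equation}
Assertions about the second one are meant to hold almost surely, for each $x$.

\begin{theorem}\label{thm:I}
Let $d\ge3$ and let $\mu$ be Zariski dense. Then $X_d$ carries no stationary
measure other than the natural lift, and for every $x\in X_d$ both sequences
\eqref{eq:averages} converge to it.
\end{theorem}

\begin{theorem}\label{thm:II}
In Case II, an ergodic stationary measure on $X_3$ is the natural lift or a
measure preserving finite extension of $\bar\nu$. For every $x\in X_3$, all
weak-$*$ limit points of both sequences \eqref{eq:averages} are stationary
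probability measures.
\end{theorem}

Theorem~\ref{thm:I} with $d=3$ is \cite[Theorem 1.6]{SS}. Theorem~\ref{thm:II}
is \cite[Theorem 1.8]{SS}, without the hypothesis made there that $\Gamma$ is
discrete or $\mu$ is absolutely continuous. The combined statement
\cite[Theorem 2.1]{SS} also follows; see Remark~\ref{rem:SS}. In Case II we need
the following theorem of Benoist and Quint \cite{BQ1}. We do not assume it: it
is the case $d=2$ of our argument.

\begin{theorem}\label{thm:BQ}
Let $d=2$ and let $\mu$ be Zariski dense. An ergodic stationary measure on $X_2$
is the Haar measure or the uniform measure on a finite $\Gamma$-orbit.
\end{theorem}

\subsection{The bundle over the circle of isotropic planes}
Let $\cC\subset\Gr_2(\bR^3)$ be the circle of planes on which $Q$ is degenerate.
Gorodnik, Li and Sert \cite{GLS} showed that $\pi^{-1}(\cC)$ is a product, and
they report that Bader, Sargent and Shapira found this independently. The
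description by polynomials below also appears in \cite{BKL}.

\begin{proposition}\label{prop:product}
There are a double cover $G_2\to\SO(Q)(\bR)$ and a $G_2$-equivariant
homeomorphism $\cC\times X_2\to\pi^{-1}(\cC)$ which carries
$\delta_p\otimes\mathrm{Haar}$ to $m_p$ for each $p\in\cC$.
\end{proposition}

\begin{proof}
Identify $v\in\bR^3$ with $v_1\xi_1^2+\sqrt2\,v_2\xi_1\xi_2+v_3\xi_2^2\in\Sym^2\bR^2$,
where $\xi_1,\xi_2$ is the standard basis of $\bR^2$. The discriminant is
$-2Q$, and $a\mapsto(\det a)\Sym^2a$ is the usual double cover. The planes of
$\cC$ are the tangent planes $y\cdot\bR^2$ to the cone of squares, where
$y\in\bR^2\smallsetminus\{0\}$. The required map is
$(y\cdot\bR^2,[\Lambda])\mapsto[y\cdot\Lambda]$. It respects the measures because
multiplication by $y$ is a linear isomorphism from $\bR^2$ to $y\cdot\bR^2$.
\end{proof}

\subsection{The idea of the proof and earlier work}
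The limit measure $\nu_b$ attached to an infinite past $b$ lives on one fibre of
$\pi$, and the task is to show that it is invariant under a unipotent group
$U_b$. For this it suffices to find two points of one $U_b$-orbit with the same
leafwise measure. Along a trajectory of the walk the leafwise measure changes
only by dilations. We therefore run two trajectories \emph{from the same point},
differing only in their first $n$ steps. The second is drawn subject to two
conditions: it accumulates nearly the same dilation as the first, and it arrives
in the same small cube. The first condition costs $O(\log n)$ bits of entropy,
whereas the position of the walk at resolution $2^{-n}$ carries at least
$\delta n$ bits. Hence, for many sizes of the cube, the distance between the two
arrival points is often comparable to that size. The later steps are shared and
are not conditioned on anything. They turn this displacement into one of size
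about $1$ along $U_b$.

The proof in \cite{SS} adapts the exponential drift of Benoist and Quint
\cite{BQ1,BQ2}. There the expanding steps are conditioned on the value of a
cocycle. They are controlled by the law of angles of \cite{BQ2}, which rests on
a local limit theorem for random matrix products. A separate argument, with
first return operators, shows that the $\nu_b$ have no atoms. For quotients by
discrete groups, Eskin and Lindenstrauss \cite{EsL}, following \cite{EMi}, avoid
the local limit theorem by means of a configuration of eight points and a time
change. The treatment of Case II in \cite{GLS} quotes these classifications.
B\'enard and He \cite{BH} prove a stronger form of Theorem~\ref{thm:BQ} in three
phases: positive dimension, growth of dimension by a multislicing theorem, and a
spectral gap. We need only an analogue of their first phase. Frisch and
Vigdorovich \cite{FV} recently gave an elementary proof of stiffness for
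$\SL_d(\bZ)$ acting on the torus, which relies on the addition law of the torus.

Several ingredients are borrowed, although we prove them here. The reduction to
unipotent invariance and the height function are those of \cite{SS}. The
contraction arguments go back to \cite{EMa} and \cite{BQ1}, and the use of equal
leafwise measures to \cite{KS}. Our averaging over stopping times is modelled on
\cite{EMi,EsL}. Splitting entropy over scales, and fixing a dilation at
logarithmic cost, are familiar in fractal geometry \cite{HS,Ho}. What we believe
to be new is the coupling of \S\ref{ssec:displacements} and its use in place of
the exponential drift. Apart from textbook material, we quote only the classical
facts on random matrix products in \S\ref{ssec:matrices}, the basic properties
of leafwise measures in \S\ref{ssec:lwm}, and Dani's theorem on the horocycle
flow.

\begin{problem}
Can the coupling be adapted to lattices of rank greater than two, or to measures
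$\mu$ that have only a finite first moment?
\end{problem}

\section{Generalities}\label{sec:gen}
Unless Case II is mentioned, $d\ge2$ and $\mu$ is Zariski dense. We write
$X=X_d$, $G=G_d$, $A=\supp\mu$ and $g_n^k=g_n\cdots g_k$, the product being the
identity when $n=k-1$.

\subsection{A restatement and the structure of the paper}
A \emph{basis} is a pair $M=(v_1,v_2)\in\bR^{2d}$ of independent vectors. It
defines a point $[M]\in X$, and we put $\area(M)=\norm{v_1\wedge v_2}$. It is
\emph{reduced} if $v_1,v_2$ realise the successive minima of the lattice they
generate. For $x\in X$ choose, in a Borel manner, a reduced basis $M(x)$ of
Euclidean norm one with $[M(x)]=x$.

\begin{definition}\label{def:spread}
Let $\nu$ be stationary. Let $x_0$ have law $\nu$ and let the $g_i$ and $g_i'$
have law $\mu$, all independently. We say that $\nu$ \emph{spreads} if there is
$\delta>0$ such that for every large $n$ there is $m\ge n$ for which the points
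\[
x_m=g_m^{n+1}\,g_n\cdots g_1x_0,\qquad x_m'=g_m^{n+1}\,g_n'\cdots g_1'x_0
\]
satisfy $\bP\bigl(\norm{M(x_m)-M(x_m')}_\infty\le2^{-n}\bigr)\le2^{-\delta n}$.
\end{definition}

\begin{theorem}\label{thm:full}
Let $\mu$ be Zariski dense and let $\nu$ be an ergodic stationary measure on $X$.
\begin{enumerate}[(a)]
\item If $\nu$ spreads, then it is the natural lift.
\item If $d\ge3$, or if $\nu$ has no atoms, then $\nu$ spreads.
\item If $\nu$ has an atom, then it is uniform on a finite $\Gamma$-orbit.
\item For every $x\in X$, all weak-$*$ limit points of the sequences
\eqref{eq:averages} are stationary probability measures. This part also holds in
Case II.
\end{enumerate}
\end{theorem}

We prove (a) in \S\ref{sec:drift}, (c) in \S\ref{sec:atoms}, (d) in
\S\ref{sec:escape} and (b) in \S\ref{sec:spread}.

Let $B=A^\bN$ and $\beta=\mu^{\otimes\bN}$, and write $gb=(g,b_1,b_2,\dots)$ for
$g\in A$ and $b\in B$. If $\nu$ is stationary, then for $\beta$-almost every $b$
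the measures $b_1\cdots b_n\nu$ converge to a probability measure $\nu_b$. These
\emph{limit measures} satisfy $\nu_{gb}=g\nu_b$ almost surely and
$\nu=\int\nu_b\dd\beta(b)$ \cite[\S2.5]{BQbook}. The limit measures of $\bar\nu$
are Dirac masses $\delta_{p_b}$, by (R3) below. So when $\nu$ is a measure on
$X$, the measure $\nu_b$ is carried by $\pi^{-1}(p_b)$.

\begin{proof}[Deduction of Theorems \ref{thm:I}--\ref{thm:BQ}]
Theorem~\ref{thm:I} follows from (a), (b), (d) and the ergodic decomposition.
Theorem~\ref{thm:BQ} follows from (a), (b) and (c).

In Case II the compact invariant set $\cC$ carries a stationary measure, which
must be $\bar\nu$. By Proposition~\ref{prop:product} we may regard an ergodic
stationary measure $\nu$ as a measure on $\cC\times X_2$. Lift $\mu$ to $G_2$ by
giving equal weight to the two preimages of each element. The lift is compactly
supported and Zariski dense, and the marginal $\nu'$ of $\nu$ on $X_2$ is ergodic
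and stationary for it. By Theorem~\ref{thm:BQ}, $\nu'$ is the Haar measure or is
uniform on a finite orbit. In particular it is invariant, so the marginals of
$\nu_b$ are $\delta_{p_b}$ and $\nu'$. Hence $\nu_b=\delta_{p_b}\otimes\nu'$ and
$\nu=\bar\nu\otimes\nu'$. Together with (d), this gives Theorem~\ref{thm:II}.
\end{proof}

\begin{remark}\label{rem:SS}
The limit measures of the natural lift are the non-atomic measures $m_{p_b}$,
and those of the finite extensions above are finitely supported. Thus we also
obtain the assertions of \cite[Theorem 2.1]{SS}, which distinguishes the two
alternatives by whether the $\nu_b$ have atoms.
\end{remark}

\subsection{Random matrix products and the boundary map}\label{ssec:matrices}
Let $V$ be one of $\bR^d$, $\wedge^2\bR^d$ and $\Sym^2\bR^d$, with its natural
Euclidean norm, and let $\norm g_V$ be the operator norm. The group $\Gamma$ acts
on $V$ strongly irreducibly and proximally \cite{GM}. We put
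\[
\kappa(g)=\norm g^2/\norm g_{\wedge^2\bR^d},
\]
the ratio of the two largest singular values of $g$. We say that $v\in V$ is
\emph{$\eta$-stretched} by $g$ if $\norm{gv}\ge\eta\norm g_V\norm v$. The
following results are due to Furstenberg and to Guivarc'h and Raugi; see
\cite[Chapter III]{BL} or \cite[Chapters 4 and 10]{BQbook}.

\begin{enumerate}[(R1)]
\item The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ have sum zero, and
$\lambda_1>\lambda_2$. Put $\lambda_V=\lambda_1$, $\lambda_1+\lambda_2$ and
$2\lambda_1$ in the three cases. For every unit vector $v\in V$, both
$\frac1n\log\norm{g_n^1}_V$ and $\frac1n\log\norm{g_n^1v}$ tend to $\lambda_V$
almost surely, and $\frac1n\bE\log\norm{g_n^1v}\to\lambda_V$ uniformly in $v$.
\item For every $\eps>0$ there is $\eta>0$ such that each $v\in V$ is, with
probability at least $1-\eps$, $\eta$-stretched by $g_n^1$ for all $n\ge0$
simultaneously.
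\item There is a Borel map $b\mapsto(\ell_b\subset p_b)$ into pairs of a line and
a plane such that $\ell_{gb}=g\ell_b$ and $p_{gb}=gp_b$ almost surely. The unique
stationary measure on $\Gr_2(\bR^d)$ has limit measures $\delta_{p_b}$.
\end{enumerate}

Fact (R2) is often stated as the almost sure positivity of
$\inf_n\norm{g_n^1v}/\norm{g_n^1}_V$ for each $v\ne0$. This infimum is
$1$-Lipschitz in $v$, so the uniform version follows from the compactness of the
unit sphere. In Case II, (R3) still holds, and so does (R1) for $\bR^3$ and
$\wedge^2\bR^3$.

\subsection{Reduction of the proof of Theorem~\ref{thm:full}(a)}
Let $\nu$ be an ergodic stationary measure on $X$. Put
\[
Z=\{(b,x)\in B\times X:\pi(x)=p_b\},\qquad
\beta^X=\int\delta_b\otimes\nu_b\dd\beta(b),
\]
and write $gz=(gb,gx)$ for $z=(b,x)$. If $z_0$ has law $\beta^X$ and is
independent of the $g_i$, then every $z_n=g_nz_{n-1}$ has law $\beta^X$. This
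chain is ergodic: a function with $F(gz)=F(z)$ for
$\mu\otimes\beta^X$-almost every $(g,z)$ is almost surely constant
\cite[Chapter 2]{BQbook}.

A \emph{frame} at $b$ is a pair $f=(e,o)$ of non-zero elements $e\in\ell_b$ and
$o\in\wedge^2p_b$. It defines the maps
\[
u_s^f(y)=y+s\,\frac{e\wedge y}{o}\,e\qquad(y\in p_b,\ s\in\bR),
\]
where the quotient of two proportional bivectors is a real number. They
parametrise the unipotent group $U_b<\SL(p_b)$ that fixes $\ell_b$, and
\begin{equation}\label{eq:flow}
gu^f_sg^{-1}=u_s^{gf},\qquad u_s^{(te,\,t'o)}=u^{(e,o)}_{st^2/t'}.
\end{equation}
Fix a Borel choice of frames $f_b=(e_b,o_b)$ made of unit vectors. By
\eqref{eq:flow}, $g$ conjugates $u_s^{f_b}$ to $u^{f_{gb}}_{\pm\chi s}$, where
$\chi=\chi(g,b)=\norm{ge_b}^2/\norm{go_b}$.

\begin{lemma}\label{lem:recurrence}
If $\rho:Z\to[0,\infty]$ is measurable and $\rho(gz)=\chi(g,b)\rho(z)$ almost
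surely, then $\rho\in\{0,\infty\}$ almost surely.
\end{lemma}

\begin{proof}
With $z_0=(b,x_0)$ we have
$\rho(z_n)=\rho(z_0)\norm{g_n^1e_b}^2/\norm{g_n^1o_b}$. The factor tends to
infinity almost surely, since $\lambda_1>\lambda_2$. So
$\bP(T^{-1}\le\rho(z_n)\le T)\to0$ for every $T>1$. This probability does not
depend on $n$.
\end{proof}

\begin{proposition}\label{prop:reduction}
If $\nu_b$ is almost surely $U_b$-invariant, then $\nu_b=m_{p_b}$ almost surely,
and so $\nu$ is the natural lift.
\end{proposition}

\begin{proof}
Let $\rho(b,x)\in(0,\infty]$ be the period of $x$ under $u^{f_b}$. By
Lemma~\ref{lem:recurrence} it is almost surely infinite. By Dani's theorem
\cite{Da}, an ergodic $U_b$-invariant probability measure on $\pi^{-1}(p_b)$ is
$m_{p_b}$ or is carried by a periodic orbit.
\end{proof}

\subsection{A lemma about nearby lattices}
For $M=(v_1,v_2)$ and $W=(w_1,w_2)$ in $\bR^{2d}$ put
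\[
q(M,W)=v_1w_2-v_2w_1\in\Sym^2\bR^d.
\]
This is bilinear, and $q(M,M)=0$. If $M$ is a basis, then unique factorisation of
polynomials shows that $q(M,W)=0$ only for $W\in\bR M$.

\begin{lemma}\label{lem:geometry}
Fix $\eta>0$. Consider sequences, with the index suppressed, of elements
$h\in G$, bases $M=(v_1,v_2)$ and $M'=(v_1',v_2')$ of norm one, and non-zero
vectors $e$ in the span of $M$. Suppose that
\begin{enumerate}[(1)]
\item $\kappa(h)\to\infty$, $\ \eta\le\kappa(h)\norm{M'-M}\le\eta^{-1}$ and
$\area(M)\ge\eta$;
\item $e$, $v_1\wedge v_2$ and $q(M,M')$ are $\eta$-stretched by $h$;
\item $h[M]\to x$, $\ h[M']\to x'$ and $\bR he\to\ell$.
\end{enumerate}
Then $x'=ux$ for a unipotent $u\neq1$ in $\SL(\pi(x))$ that fixes $\ell$.
\end{lemma}

\begin{proof}
Put
\[
\hat h=h/\norm h,\qquad W=(w_1,w_2)=\kappa(h)(M'-M),\qquad
o=(hv_1\wedge hv_2)/\norm h_{\wedge^2\bR^d}.
\]
Then $\eta^2\le\norm o\le1$. Pass to a subsequence along which $\hat h$, $M$, $W$
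and $o$ converge, and mark the limits with the subscript $\infty$. Since
$\kappa(h)\to\infty$, the map $\hat h_\infty$ has rank one, say
$\hat h_\infty(y)=\alpha(y)e_\infty$. Since $e$ is $\eta$-stretched, $e_\infty$
spans $\ell$.

The vector $W_\infty$ is non-zero. It is orthogonal to $M_\infty$, because $M$
and $M'$ are unit vectors and $M'-M\to0$. Hence
$q_\infty=q(M_\infty,W_\infty)\ne0$. Now $q(M,W)=\kappa(h)q(M,M')$ is
$\eta$-stretched, so $\hat h_\infty q_\infty\ne0$. We have
$\hat h_\infty q_\infty=s\,e_\infty^2$ with
\[
s=\lim\bigl(\alpha(v_1)\alpha(w_2)-\alpha(v_2)\alpha(w_1)\bigr),
\]
and therefore $s\neq0$.

Let $\phi$ be the linear map on the span of $hM$ that sends $hv_i$ to $hv_i'$.
By Cramer's rule and the definition of $\kappa$,
\[
\phi(y)=y+\frac{\hat hv_1\wedge y}{o}\,\hat hw_2
-\frac{\hat hv_2\wedge y}{o}\,\hat hw_1 .
\]
So if $y\to y_\infty$, then $\phi(y)\to u(y_\infty)$, where
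$u(y)=y+s\frac{e_\infty\wedge y}{o_\infty}e_\infty$. Choose bases representing
$h[M]$ that converge to a basis representing $x$. Their images under $\phi$
represent $h[M']$, and so $x'=ux$.
\end{proof}

\begin{remark}
We will obtain the hypothesis on $q(M,M')$ from (R2). This is not possible in
Case II, where $\Sym^2\bR^3$ is reducible, and that is why we pass to $X_2$
there.
\end{remark}

\section{The drift argument - Proof of Theorem~\ref{thm:full}(a)}\label{sec:drift}
In this section $\nu$ is an ergodic stationary measure that spreads.

\subsection{Leafwise measures}\label{ssec:lwm}
Let $\cM$ be the set of Radon measures on $\bR$ whose support contains $0$, taken
up to positive multiples. Normalise them so that $\max(1-|s|,0)$ has integral
one, and use the weak-$*$ topology. Then $\cM$ is separable and metrisable, and
$\bR^\times$ acts continuously on it by dilations.

We use the following standard construction \cite[\S4]{BQ1}, \cite[\S6]{EiL}. Let
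$(u_s)$ be a Borel flow with discrete stabilisers on a standard Borel probability
space $(Y,\theta)$. There is a Borel map $\sigma:Y\to\cM$, unique up to null
sets, such that for every measurable partition of a Borel set into bounded open
pieces of orbits, the conditional measure of $\theta$ at almost every $y$ is
proportional to the image under $s\mapsto u_sy$ of the corresponding restriction
of $\sigma(y)$. These \emph{leafwise measures} have two further properties.
\begin{enumerate}[(L1)]
\item There is a conull set such that, whenever $y$ and $u_sy$ belong to it,
$\sigma(y)$ is proportional to the translate of $\sigma(u_sy)$ by $s$.
\item If $\sigma(y)$ is almost surely the Lebesgue measure, then $\theta$ is
invariant under the flow.
\end{enumerate}

Let $\sigma(z)$ be the leafwise measures of $\beta^X$ for the flow
$(b,x)\mapsto(b,u_s^{f_b}x)$ on $Z$. For a frame $f=(te_b,t'o_b)$, let
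$\sigma(z,f)$ be the image of $\sigma(z)$ under $s\mapsto st'/t^2$. The flow does
not move $b$, so conditioning first on $b$ does not alter the conditional
measures on pieces of orbits. Thus, for almost every $b$, the $\sigma((b,x),f)$
are the leafwise measures of $\nu_b$ for $u^f$. Since $g$ carries $(\nu_b,u^f)$
to $(\nu_{gb},u^{gf})$, uniqueness gives, for almost every $(g,z)$,
\begin{equation}\label{eq:invariance}
\sigma(gz,gf)=\sigma(z,f)\qquad\text{for all frames $f$ at $b$.}
\end{equation}
In particular $\sigma(gz)$ is the dilate of $\sigma(z)$ by $\pm\chi(g,b)$. Let
$S(z)<\bR$ be the closed group of translations that map $\sigma(z)$ to a multiple
of itself.

\begin{lemma}\label{lem:stabiliser}
If $S(z)\ne\{0\}$ with positive probability, then $\nu_b$ is almost surely
$U_b$-invariant.
\end{lemma}

\begin{proof}
By ergodicity $S(z)\ne\{0\}$ almost surely. Lemma~\ref{lem:recurrence}, applied
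to the finite function $\inf(S(z)\cap(0,\infty))$, gives $S(z)=\bR$. Translations
then multiply $\sigma(z)$ by a continuous positive character, so
$\sigma(z)=\exp(a(z)s)\dd s$ for some $a(z)\in\bR$. The same lemma, applied to
$1/|a|$, gives $a=0$. Now use (L2).
\end{proof}

\subsection{Constructing the displacements}\label{ssec:displacements}
Let $\delta$ be as in Definition~\ref{def:spread}. Fix an integer
$r\ge4(1+4d)/\delta$ so large that $L=2^r$ satisfies
\begin{equation}\label{eq:L}
\kappa(gh)\le L\kappa(h)\qquad(g\in A,\ h\in G),
\end{equation}
and put $c=\delta/(4dr)$. Let $n$ be large, let $m\ge n$ be given by
Definition~\ref{def:spread}, and put $J=\lceil n/r\rceil$.

Start the chain at $z_0=(b,x_0)$ with law $\beta^X$, and write $x_j=g_j^1x_0$ and
$(e_j,o_j)=g_j^1f_b$. The logarithms of $\norm{e_n}$ and $\norm{o_n}$ are $O(n)$.
By specifying these logarithms and the two directions up to a small multiple of
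$1/n$, we divide the possible values of $(e_n,o_n)$ into $n^{O(1)}$ Borel
\emph{cells}, so that any two pairs in one cell satisfy
\begin{equation}\label{eq:cell}
\norm{e'-e}\le\norm e/n,\qquad\norm{o'-o}\le\norm o/n.
\end{equation}
Let $D_k$ be the half-open cube of the grid $L^{-k}\bZ^{2d}$ that contains
$M(x_m)$, and put
\[
Y=\bigl(z_0,\ g_{n+1},\dots,g_m,\ \text{the cell of }(e_n,o_n)\bigr).
\]

For $0\le k<J$ we \emph{resample the first $n$ steps given $(Y,D_k)$}. That is, we
draw $(g_1^{(k)},\dots,g_n^{(k)})$ from the conditional law of $(g_1,\dots,g_n)$
given $(Y,D_k)$, conditionally independently of everything else. We keep $z_0$
and all the steps $g_i$ with $i>n$. A superscript $(k)$ marks the objects built
from the new sequence of steps. The following properties hold by construction.
\begin{enumerate}[(C1)]
\item Jointly with $z_0$, the new sequence has the same law as the old one.
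\item The steps $g_i$ with $i>m$ are independent of $z_0$ and of the first $m$
steps of both sequences, taken together.
\item Almost surely $(e_n^{(k)},o_n^{(k)})$ lies in the cell of $(e_n,o_n)$, and
$\norm{M(x_m^{(k)})-M(x_m)}_\infty\le L^{-k}$.
\end{enumerate}
Let $E_k$ be the event that $\norm{M(x_m^{(k)})-M(x_m)}_\infty\ge L^{-k-1}$.

\begin{lemma}\label{lem:entropy}
For all large $n$ we have $\sum_{k<J}\bP(E_k)\ge cn$.
\end{lemma}

\begin{proof}
We measure the Shannon entropy $H$ in bits. Put $Y_0=(z_0,g_{n+1},\dots,g_m)$.
Given $Y_0$, the points $x_m$ and $x_m'$ of Definition~\ref{def:spread} are
independent and have the same law. Since $L^{-J}\le2^{-n}$, two applications of
Jensen's inequality give
\[
H(D_J\mid Y_0)\ge-\log_2\bE\sum_D\bP(D_J=D\mid Y_0)^2
=-\log_2\bP\bigl(M(x_m')\in D_J\bigr)\ge\delta n.
\]
There are $n^{O(1)}$ cells, and $D_0$ takes at most $3^{2d}$ values. So
\begin{equation}\label{eq:chain}
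\sum_{k<J}H(D_{k+1}\mid Y,D_k)=H(D_J\mid Y,D_0)\ge\delta n-O(\log n).
\end{equation}

Given $(Y,D_k)$, the point $x_m^{(k)}$ is independent of $D_{k+1}$. We may
therefore add it to the conditioning in the $k$-th term. It then takes one bit to
say whether $E_k$ occurs. If it does not, $D_{k+1}$ is one of $3^{2d}$ cubes
determined by $x_m^{(k)}$. If it does, $D_{k+1}$ is one of the $2^{2dr}$ subcubes
of $D_k$. Hence
\[
H(D_{k+1}\mid Y,D_k)\le1+4d+2dr\,\bP(E_k).
\]
By the choice of $r$ we have $(1+4d)J\le\delta n/4+O(1)$. Comparing with
\eqref{eq:chain}, we get $2dr\sum_k\bP(E_k)\ge\delta n/2$ for large $n$.
\end{proof}

\subsection{The drift}\label{ssec:drift}
\begin{proof}[Proof of Theorem~\ref{thm:full}(a)]
By Proposition~\ref{prop:reduction} and Lemma~\ref{lem:stabiliser}, it is enough
to reach a contradiction from the assumption that $S(z)=\{0\}$ almost surely.

\smallskip\noindent\textbf{Step 1: choices that do not depend on $n$.}
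Put $\eps=c/11$, and fix an integer $R$ with $R(\lambda_1-\lambda_2)>1$. Choose
$\eta>0$ so that (R2) holds for this $\eps$ in all three representations, and so
that $\nu\{x:\area(M(x))<\eta\}\le\eps$. By Lusin's theorem there is a compact set
$K\subset Z$ with $\beta^X(K)\ge1-\eps/(2R)$ on which $S(z)=\{0\}$, property (L1)
holds, and $z\mapsto(f_b,\sigma(z))$ is continuous. Then $\sigma(z,f)$ is jointly
continuous in $z\in K$ and the frame $f$.

\smallskip\noindent\textbf{Step 2: finding a good scale.}
For $k<J$ let $N_k$ be the first $N\ge m$ with $\kappa(g_N^{m+1})\ge L^k$. It is
almost surely finite by (R1), and it is the same for the old and the new steps.
By \eqref{eq:L},
\begin{equation}\label{eq:stop}
L^k\le\kappa(g_{N_k}^{m+1})<L^{k+1},\qquad\text{and so}\qquad m=N_0<N_1<N_2<\cdots.
\end{equation}
We claim that for every large $n$ there is $k\ge\eps n$ such that, with positive
probability, $E_k$ occurs together with the following three events.
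\begin{enumerate}[(i)]
\item $\area(M(x_m))\ge\eta$.
\item The vectors $e_n$ and $o_n$ are $\eta$-stretched by $g_{N_k}^{n+1}$, and the
vectors $e_m$, $o_m$ and $q(M(x_m),M(x_m^{(k)}))$ are $\eta$-stretched by
$g_{N_k}^{m+1}$.
\item Both $z_{N_k}$ and $z_{N_k}^{(k)}$ belong to $K$.
\end{enumerate}

We sum the probabilities of failure over the $J\le n$ values of $k$. For (i) the
sum is at most $\eps n$, because $x_m$ has law $\nu$. Each of the five vectors in
(ii) is independent of the sequence of steps applied to it; for the last one this
is (C2). Since (R2) covers all lengths of the product at once, the sum for (ii) is
at most $5\eps n$.

For (iii), note that $L^k\le2^n$. By (R1) and the choice of $R$, we have
$\bP(N_k>m+Rn)\le\eps$ for all $k<J$ once $n$ is large. The times $N_k$ are
distinct and each $z_N$ has law $\beta^X$, so
\[
\sum_{k<J}\bP\bigl(N_k\le m+Rn,\ z_{N_k}\notin K\bigr)
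\le\sum_{N=m}^{m+Rn}\bP(z_N\notin K)\le\eps n.
\]
By (C1), no term on the left changes when $z_{N_k}$ is replaced by
$z^{(k)}_{N_k}$. So the sum for (iii) is at most $3\eps n$.

Finally, at most $\eps n+1$ indices satisfy $k<\eps n$. Since $10\eps n+1<cn$ for
large $n$, the claim follows from Lemma~\ref{lem:entropy}.

\smallskip\noindent\textbf{Step 3: passing to the limit.}
For each large $n$ choose such a $k$ and one outcome in this event. We may assume
that the outcome satisfies (C3), and that the identities in (R3) and
\eqref{eq:invariance} hold along both trajectories. Write $N=N_k$, and use a prime
in place of the superscript $(k)$. Let $n\to\infty$ along a subsequence for which
$z_N$ and $z_N'$ converge in $K$. Their $B$-coordinates begin with the same
$N-n\ge k\geq\eps n$ letters. So the limits have the form $z=(b,x)$ and
$z'=(b,x')$, with the same $b$.

Apply Lemma~\ref{lem:geometry} to $h=g_N^{m+1}$, $M=M(x_m)$, $M'=M(x_m')$ and
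$e=e_m$. By $E_k$, (C3) and \eqref{eq:stop},
\[
L^{-1}\le\kappa(h)\norm{M'-M}_\infty\le L.
\]
With (i) and (ii), this gives hypotheses (1) and (2) for a smaller constant
$\eta$. By the continuity of $f_b$ on $K$, the lines $\bR he_m=\bR e_N$ converge
to $\ell_b$. We conclude that
\begin{equation}\label{eq:displaced}
x'=u_s^{f_b}x\qquad\text{for some }s\ne0.
\end{equation}

Next, (C3), \eqref{eq:cell} and (ii) give
\[
\norm{e_N'-e_N}\le\norm{g_N^{n+1}}\,\norm{e_n}/n\le\norm{e_N}/(\eta n),
\]
and likewise $\norm{o_N'-o_N}\le\norm{o_N}/(\eta n)$. So along a further
subsequence the frames
\[
\hat f=\Bigl(\frac{e_N}{\norm{e_N}},\frac{o_N}{\norm{o_N}}\Bigr)
\qquad\text{and}\qquad
\hat f'=\Bigl(\frac{e_N'}{\norm{e_N}},\frac{o_N'}{\norm{o_N}}\Bigr)
\]
converge to the same frame $f$ at $b$. Both trajectories start at $z_0$, so
\eqref{eq:invariance} gives
\[
\sigma(z_N,\hat f)
=\sigma\Bigl(z_0,\Bigl(\frac{e_0}{\norm{e_N}},\frac{o_0}{\norm{o_N}}\Bigr)\Bigr)
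=\sigma(z_N',\hat f').
\]
By continuity $\sigma(z,f)=\sigma(z',f)$, that is, $\sigma(z)=\sigma(z')$. Now
\eqref{eq:displaced} and (L1) show that $0\ne s\in S(z)$. This contradicts
$z\in K$.
\end{proof}

\section{Proof of Theorem~\ref{thm:full}(c)}\label{sec:atoms}
We record the usual maximum principle in a form that also serves in
\S\ref{ssec:plane}.

\begin{lemma}\label{lem:max}
Let $\nu$ be stationary. Consider a $G$-invariant family of Borel subsets of $X$,
any two of which meet in a $\nu$-null set. If some member has positive measure,
then the members of maximal measure form a non-empty finite family, and
$\mu$-almost every $g$ permutes them.
\end{lemma}

\begin{proof}
For each $t>0$, at most $1/t$ members have measure at least $t$. So the maximum is
attained, and only finitely often. If $F$ attains it, then
$\nu(F)=\int\nu(g^{-1}F)\dd\mu(g)$ shows that $g^{-1}F$ attains it for almost
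every $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}(c)]
Apply the lemma to singletons. The stabiliser of a finite set is a closed group,
so the heaviest atoms form a finite $\Gamma$-invariant set. The uniform measure on
a $\Gamma$-orbit in this set is stationary and is dominated by a multiple of
$\nu$. It equals $\nu$, because $\nu$ is extreme.
\end{proof}

\section{Non-escape of mass}\label{sec:escape}
This section uses only (R1) for $\bR^d$ and $\wedge^2\bR^d$, so it also applies in
Case II. We write $P\varphi(x)=\int\varphi(gx)\dd\mu(g)$.

\begin{lemma}\label{lem:moment}
Let $G$ act on a set $\Omega$, and let $\psi:G\times\Omega\to(0,\infty)$ be
continuous in $g$ and satisfy $\psi(gh,\omega)=\psi(g,h\omega)\psi(h,\omega)$.
Suppose that $\log\psi$ is bounded on $A\times\Omega$, and that
$\inf_\omega\bE\log\psi(g_j^1,\omega)\ge1$ for some $j$. Then for every small
$\tau>0$, the numbers $a_n=\sup_\omega\bE\,\psi(g_n^1,\omega)^{-\tau}$ decay
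exponentially.
\end{lemma}

\begin{proof}
Let $C$ bound $|\log\psi(g_j^1,\omega)|$. Since $\exp(-t)\le1-t+t^2$ for
$|t|\le1$, we have $a_j\le1-\tau+C^2\tau^2<1$ for small $\tau$. The sequence $a_n$
is submultiplicative.
\end{proof}

Let $\Lambda$ be the representative of $x\in X$ of covolume one, and let
$(v_1,v_2)$ be a reduced basis of $\Lambda$. The \emph{height} of $x$ is
$\hgt(x)=\norm{v_1}^{-2}$. It is continuous, and it is proper by Mahler's
criterion. From $1\le\norm{v_1}\norm{v_2}\le2/\sqrt3$ we get
\begin{equation}\label{eq:reduced}
\hgt(x)\ge\frac12,\qquad\norm{v_2}\ge1,\qquad
\frac{\norm{v_1}}{\norm{v_2}}\ge\frac1{2\hgt(x)},\qquad
\area(M(x))\ge\frac1{3\hgt(x)}.
\end{equation}

\begin{proposition}\label{prop:height}
For every small $\tau>0$, and every $n_0$ that is large in terms of $\tau$, there
is $C$ with
\begin{equation}\label{eq:height}
P^{n_0}\hgt^\tau\le\tfrac12\hgt^\tau+C.
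\end{equation}
Consequently $\sup_nP^n\hgt^\tau(x)<\infty$ for every $x$, and
$\int\hgt^\tau\dd\nu<\infty$ for every stationary $\nu$.
\end{proposition}

\begin{proof}
For non-zero $v\in\bR^d$ and $o\in\wedge^2\bR^d$ put
\[
\psi(g,(v,o))=\frac{\norm{gv}^2}{\norm v^2}\cdot\frac{\norm o}{\norm{go}}.
\]
Lemma~\ref{lem:moment} applies by (R1), since $\lambda_1>\lambda_2$. The vectors
of $\Lambda$ outside $\bR v_1$ have length at least one. So if $g$ is a product of
$n_0$ elements of $A$, then
\[
\hgt(gx)\le\max\bigl\{\hgt(x)/\psi(g,(v_1,v_1\wedge v_2)),\ C'\bigr\},
\]
where $C'$ depends only on $A$ and $n_0$. This proves \eqref{eq:height}.

Iteration gives $P^{jn_0}\hgt^\tau\le2^{-j}\hgt^\tau+2C$. One step changes the
height by a bounded factor, so the first consequence follows. If $\nu$ is
stationary and $T>0$, then
\[
\int\min(\hgt^\tau,T)\dd\nu\le\int\min(2^{-j}\hgt^\tau+2C,\,T)\dd\nu.
\]
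Let $j\to\infty$ and then $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}(d)]
By Proposition~\ref{prop:height} the measures $\mu^{*k}*\delta_x$ are tight. The
limit points of their averages are therefore probability measures, and they are
clearly stationary.

For the second sequence we use Breiman's argument \cite{Br}. Put $x_k=g_k^1x$. Let
$\varphi$ be continuous with $\sup_k\bE\,\varphi(x_k)^2<\infty$, and let $j\ge1$.
When $k$ runs through a residue class modulo $j$, the variables
$\varphi(x_{k+j})-P^j\varphi(x_k)$ are martingale differences bounded in $L^2$.
Hence
\begin{equation}\label{eq:lln}
\frac1n\sum_{k=1}^n\bigl(\varphi(x_{k+j})-P^j\varphi(x_k)\bigr)\to0
\qquad\text{almost surely.}
\end{equation}
Take $\varphi=\hgt^\tau$ and $j=n_0$, with $\tau$ so small that
Proposition~\ref{prop:height} also applies to $2\tau$. By \eqref{eq:height} and
\eqref{eq:lln}, the sums $\Sigma_n=\sum_{k=1}^n\varphi(x_k)$ satisfy
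$\Sigma_n\le\frac12\Sigma_n+Cn+o(n)$. So $\Sigma_n/n$ is almost surely bounded, and
the empirical measures are tight. Taking $j=1$ and letting $\varphi$ range over a
countable dense subset of $C_c(X)$, we see that their limit points are stationary.
\end{proof}

\section{Stationary measures spread}\label{sec:spread}
We now prove Theorem~\ref{thm:full}(b), in the notation of
Definition~\ref{def:spread}. A probability is \emph{exponentially small} if it is
$O(2^{-\delta n})$ for some $\delta>0$. The point $x_m$ has law $\nu$. By
Proposition~\ref{prop:height} and \eqref{eq:reduced}, the probability that
$\area(M(x_m))<2^{-n/2}$ is exponentially small, uniformly in $m$. It is therefore
enough to choose $m=m(n)$ so that the event
\begin{equation}\label{eq:collision}
\area(M(x_m))\ge2^{-n/2}\quad\text{and}\quad\norm{M(x_m)-M(x_m')}_\infty\le2^{-n}
\end{equation}
has exponentially small probability.

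\subsection{The case $d\ge3$}
Here the planes of the two lattices already keep them apart.

\begin{lemma}\label{lem:projective}
Let $V=\bR^d$, or let $d\ge3$ and $V=\wedge^2\bR^d$. Uniformly over unit vectors
$v,v'\in V$, the probability that $g_n^1v/\norm{g_n^1v}$ lies within $2^{-n/4}$ of
$v'$ is exponentially small.
\end{lemma}

\begin{proof}
Let $C\ge2$ bound $\norm{g^{-1}}_V$ on $A$, and let $j$ be the largest integer with
$C^j\le2^{n/4}$. After conditioning on the first $n-j$ steps and changing $v$, we
may replace $g_n^1$ by a product $g$ of $j$ steps. If $gv/\norm{gv}$ is within
$2^{-n/4}$ of $v'$, then
\[
\norm{g^{-1}v'}\le\norm{gv}^{-1}+1.
\]
So $\norm{gv}\le1$ or $\norm{g^{-1}v'}\le2$. By (R1) we have $\lambda_V>0$, both
for $\mu$ and for its image under inversion, which is also Zariski dense. Apply
Lemma~\ref{lem:moment} to both measures, with $\psi(g,v)=\norm{gv}/\norm v$. By
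Markov's inequality, the probabilities of the two events decay exponentially in
$j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}(b) for $d\ge3$]
Take $m=n$. On the event \eqref{eq:collision}, the unit bivectors of the planes
$\pi(x_n)$ and $\pi(x_n')$ agree, up to sign, within $O(2^{-n/2})$. Condition on
$x_0$ and $x_n'$, and apply Lemma~\ref{lem:projective} in $\wedge^2\bR^d$.
\end{proof}

This completes the proof of Theorem~\ref{thm:I}.

\subsection{The case $d=2$}\label{ssec:plane}
Assume that $d=2$ and that $\nu$ has no atoms. We show that the first $n$ steps
lead to distinct points, and that the shared steps then move these points apart.

\begin{lemma}\label{lem:distinct}
The probability that $x_n=x_n'$ is exponentially small.
\end{lemma}

\begin{proof}
Call an orbit of a non-trivial one-parameter subgroup of $G$ on $X$ a
\emph{curve}. Distinct orbits of one subgroup are disjoint. Orbits of different
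subgroups have different tangent lines wherever they meet, so they meet in a
countable set. Thus a curve determines a line in $\mathfrak{sl}_2(\bR)$, and
distinct curves meet in a $\nu$-null set. If some curve had positive measure,
Lemma~\ref{lem:max} would give a finite $\Gamma$-invariant set of lines in
$\mathfrak{sl}_2(\bR)$, which Zariski density forbids. So every curve is null.

Let $h\in G\smallsetminus\{\pm1\}$. For $a\in G$, the element $h$ fixes
$[a\bZ^2]$ exactly when $a^{-1}ha\in\GL_2(\bZ)$. The elements $a$ with a given
value of $a^{-1}ha$ form a coset of the centraliser of $h$, which is a
one-dimensional Lie group. So the fixed set of $h$ is a countable union of curves,
and it is null.

Since $x_0$ is independent of the steps, it follows that almost surely $x_n=x_n'$
only if $g_n\cdots g_1=\pm g_n'\cdots g_1'$. Condition on the $g_i'$ and apply
Lemma~\ref{lem:projective} in $\bR^2$.
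\end{proof}

For $a\in\SL_2(\bR)$ let $a^\circ=a-\frac12(\tr a)I=\frac12(a-a^{-1})$ be its
traceless part, and put
\[
\Delta(x,x')=\min\{\norm{a^\circ}:a\in\SL_2(\bR),\ ax=x'\}.
\]
Since $(\frac12\tr a)^2=1-\det a^\circ$, a bound on $a^\circ$ gives a bound on $a$.
So the minimum is attained, and it is positive when $x\ne x'$.

\begin{lemma}\label{lem:repulsion}
There are $\tau>0$, $n_0$ and $C$ such that for all $x\ne x'$,
\[
\limsup_{j\to\infty}\ \bE\,\Delta(g_{jn_0}^1x,\ g_{jn_0}^1x')^{-\tau}\le C.
\]
\end{lemma}

\begin{proof}
Let $a$ attain the minimum for $(x,x')$, and let $a_1\ne\pm a$ be another element
of $\SL_2(\bR)$ with $a_1x=x'$. We claim that $t=\norm{a_1^\circ}$ is at least a
constant multiple of $1/\hgt(x)$. As $\hgt\ge\frac12$, we may assume that $t\le1$.
Then $a^{-1}$ and $a_1$ are bounded and lie within $t$ of scalar matrices, so
$\gamma=a^{-1}a_1$ satisfies $\norm{\gamma^\circ}=O(t)$. On the other hand,
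$\gamma\ne\pm1$ preserves the lattice $\Lambda$ that represents $x$. Hence
$2\gamma^\circ=\gamma-\gamma^{-1}$ is a non-zero endomorphism of $\Lambda$. It maps
a vector of the reduced basis to a non-zero lattice vector, so its norm is at least
$\norm{v_1}/\norm{v_2}$. The claim follows from \eqref{eq:reduced}.

The elements taking $gx$ to $gx'$ are the conjugates by $g$ of those taking $x$ to
$x'$. So if $g$ is a product of $n_0$ elements of $A$, the claim gives
\[
\Delta(gx,gx')^{-\tau}\le\norm{ga^\circ g^{-1}}^{-\tau}+C_1\hgt(x)^\tau,
\]
where $C_1$ does not depend on $x$ or $x'$. Up to the sign $\det g$, conjugation on
traceless matrices is the representation $\Sym^2\bR^2$. By (R1) and
Lemma~\ref{lem:moment}, we can choose $\tau$ and $n_0$ so that the first term on
the right has expectation at most $\frac12\norm{a^\circ}^{-\tau}$, and so that
\eqref{eq:height} holds. The function
\[
F(x,x')=\Delta(x,x')^{-\tau}+4C_1\hgt(x)^\tau
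\]
then satisfies $\bE\,F(g_{n_0}^1x,g_{n_0}^1x')\le\frac34F(x,x')+C_2$ for a constant
$C_2$. Iteration proves the lemma with $C=4C_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}(b) for $d=2$]
Regard bases as $2\times2$ matrices. On the event \eqref{eq:collision} we have
$M(x_m')M(x_m)^{-1}=I+O(2^{-n/2})$. Rescaling this matrix to determinant one shows
that $\Delta(x_m,x_m')\le2^{-n/4}$ when $n$ is large.

Take $m=n+jn_0$. Conditionally on $(x_n,x_n')$, apply Lemma~\ref{lem:repulsion}
and Markov's inequality. Conditional probabilities are bounded by one, so Fatou's
lemma gives
\[
\limsup_{j\to\infty}\ \bP\bigl(x_n\ne x_n',\ \Delta(x_m,x_m')\le2^{-n/4}\bigr)
\le C\,2^{-\tau n/4}.
\]
Choose $j$ for which this probability is at most $2C\,2^{-\tau n/4}$. Together with
Lemma~\ref{lem:distinct}, this shows that \eqref{eq:collision} has exponentially
small probability.
\end{proof}

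\begin{thebibliography}{EMa04}

\bibitem[BH24]{BH}
T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random
walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem[BQ11]{BQ1}
Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des
espaces homog\`enes}, Ann. of Math. (2) \textbf{174} (2011), 1111--1162.

\bibitem[BQ13]{BQ2}
Y. Benoist and J.-F. Quint, \emph{Stationary measures and invariant subsets of
homogeneous spaces (II)}, J. Amer. Math. Soc. \textbf{26} (2013), 659--734.

\bibitem[BQ16]{BQbook}
Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Ergeb. Math.
Grenzgeb. (3), vol. 62, Springer, 2016.

\bibitem[BKL26]{BKL}
M. Bersudsky, S. Kim and S. Lim, \emph{Irreducible $\SL_2(\bR)$-action on projective
$k$-lattices and Frobenius numbers}, arXiv:2611.23579.

\bibitem[BL85]{BL}
P. Bougerol and J. Lacroix, \emph{Products of random matrices with applications to
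Schr\"odinger operators}, Birkh\"auser, 1985.

\bibitem[Bre60]{Br}
L. Breiman, \emph{The strong law of large numbers for a class of Markov chains},
Ann. Math. Statist. \textbf{31} (1960), 801--803.

\bibitem[Dan78]{Da}
S. G. Dani, \emph{Invariant measures of horospherical flows on noncompact
homogeneous spaces}, Invent. Math. \textbf{47} (1978), 101--138.

\bibitem[EiL10]{EiL}
M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous
spaces}, Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc., vol. 10,
Amer. Math. Soc., 2010, 155--241.

\bibitem[EsL]{EsL}
A. Eskin and E. Lindenstrauss, \emph{Random walks on locally homogeneous spaces},
preprint.

\bibitem[EMa04]{EMa}
A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite
volume homogeneous manifolds}, Random walks and geometry, de Gruyter, 2004,
431--444.

\bibitem[EMi18]{EMi}
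A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the
$\SL(2,\bR)$ action on moduli space}, Publ. Math. Inst. Hautes \'Etudes Sci.
\textbf{127} (2018), 95--324.

\bibitem[FV26]{FV}
J. Frisch and I. Vigdorovich, \emph{Stationary measures on compact abelian groups},
arXiv:2612.45462.

\bibitem[GM89]{GM}
I. Ya. Gol'dsheid and G. A. Margulis, \emph{Lyapunov exponents of a product of
random matrices}, Uspekhi Mat. Nauk \textbf{44} (1989), no. 5, 13--60.

\bibitem[GLS22]{GLS}
A. Gorodnik, J. Li and C. Sert, \emph{Stationary measures for $\SL_2(\bR)$-actions
on homogeneous bundles over flag varieties}, arXiv:2211.06911.

\bibitem[Hoc14]{Ho}
M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for
entropy}, Ann. of Math. (2) \textbf{180} (2014), 773--822.

\bibitem[HS12]{HS}
M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal
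measures}, Ann. of Math. (2) \textbf{175} (2012), 1001--1059.

\bibitem[KS96]{KS}
A. Katok and R. J. Spatzier, \emph{Invariant measures for higher-rank hyperbolic
abelian actions}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 751--778.

\bibitem[SS19]{SS}
O. Sargent and U. Shapira, \emph{Dynamics on the space of 2-lattices in 3-space},
Geom. Funct. Anal. \textbf{29} (2019), 890--948; arXiv:1708.04464.

\end{thebibliography}
\end{document}
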